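\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Random unitaries and amenable linear groups\\
without the classification of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Breuillard and Pisier proved that if $G\subset U(d)$ is amenable as a discrete
group, then the mean of $\sup_{g\in G}|\tr(ug)|$ over $u\in U(d)$ is
$O(\sqrt{d\log d})$, and the subgaussian norm of the trace on $\bar G$ is at
least of order $\sqrt{d/\log d}$. Their proof depends on the classification of
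finite simple groups, through Collins' bound in Jordan's theorem. We give a
short proof that avoids the classification. The main step shows, by linear
algebra and a congruence, that every finite subgroup of $U(d)$ has an Abelian
subgroup of index $d^{O(d)}$.
\end{abstract}

\noindent
Write $U(d)$ for the unitary group of $\C^d$ and $m_K$ for the Haar probability
measure of a compact group $K$. Given a representation $\pi:G\to U(d)$, let $K$
be the closure of $\pi(G)$. The subgaussian norm of the character $\chi_\pi$ is
\[
\|\chi_\pi\|_{\psi_2}
=\inf\Big\{c>0\ \Big|\ \int_K \exp(|\tr(g)/c|^2)\,m_K(dg)\le e\Big\}.
\]
When $G$ is compact and $\pi$ is continuous, one can equally well integrate over
$G$. Our subject is the main result of \cite{BP}, which is Theorem 5.7 there.

\begin{thm}[Breuillard--Pisier]\label{main}
There are absolute constants $c_1,c_2>0$ with the following property. Let $G$ be
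finite, or amenable as a discrete group, let $d>1$, and let $\pi:G\to U(d)$ be a
representation. Then
\[
\int_{U(d)}\sup_{g\in G}|\tr(u\pi(g))|\,m_{U(d)}(du)\le c_1\sqrt{d\log d}
\qquad\text{and}\qquad
\|\chi_\pi\|_{\psi_2}\ge c_2\sqrt{d/\log d}.
\]
\end{thm}

Both orders of growth are attained by the signed permutation matrices \cite{BP}.
The difficulty of the theorem lies in the following quantitative form of
Jordan's theorem.

\begin{thm}\label{jordan}
There is an absolute constant $C$ such that, for $d>1$, every finite subgroup of
$GL(d,\C)$ has an Abelian subgroup of index at most $d^{Cd}$.
\end{thm}

In \cite{BP} this is taken from Collins \cite{Co}, who sharpened work of
Weisfeiler \cite{We} and found the optimal bound $(d+1)!$ for the index of a
normal Abelian subgroup when $d\ge71$. Both Weisfeiler and Collins use the
classification of finite simple groups. The simplest known proof of Jordan's
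theorem, due to Frobenius and recently streamlined by M\"uller \cite{Mu}, gives
$25^{d^2}$. According to \cite{Mu}, the best bound previously available without
the classification is Blichfeldt's $\exp O(d^2/\log d)$ \cite{Bl}. It yields only
$d/\sqrt{\log d}$ and $\sqrt{\log d}$ in Theorem \ref{main}.

The simplification offered here is a direct proof of Theorem \ref{jordan}, given
in \S\ref{s1} and \S\ref{s2}, which replaces both the classification and
\cite{Co}. Apart from textbook facts, the only result that we quote in proving
Theorem \ref{main} is the Tits alternative. As in \cite{BP}, it is needed only
for infinite groups and supplies no quantitative information. We do not recover
the optimal bound $(d+1)!$, which Theorem \ref{main} does not require.

Like Blichfeldt, we treat one prime $p$ at a time. The spectral projections of an
Abelian $p$-group in dimension $w$ have $p$-adic norm at most $p^{(w-1)/(p-1)}$,
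however large the group is. We play this against a congruence modulo nearly the
order of the group. It follows that an Abelian $p$-subgroup which fails to
commute with a conjugate has small projective image on some invariant subspace.
Repeating this, we descend from a Sylow subgroup into a normal $p$-subgroup, at a
cost of roughly $p^{O(d/p)}$. Mertens' estimate for $\sum(\log p)/p$ then gives
$d^{O(d)}$.

The closest earlier argument that we know is that of Feit and Thompson \cite{FT}.
Building on Brauer \cite{Br}, they showed that the Sylow $p$-subgroup is normal
when $p>2d+1$. We borrow two of their ideas: to reach a trivial intersection
configuration through a minimal counterexample, and to examine the irreducible
constituents of $\chi\bar\chi$. Obtaining a congruence by splitting an invariant
sum into orbits of a $p$-group is the classical device behind Brauer's
homomorphism. In \S\ref{s3} and \S\ref{s4} we follow the plan of \cite{BP}, with
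more elementary proofs.

\section{Weights and $p$-adic norms}\label{s1}

The \emph{weights} of a finite Abelian group acting on a complex vector space are
the characters that occur in it. The space is the direct sum of the corresponding
\emph{weight spaces}. Fix a prime $p$ and put
\[
\Delta_w=p^{(w-1)/(p-1)}\le p^{2w/p}.
\]
By Legendre's formula for the power of $p$ in $w!$,
\begin{equation}\label{leg}
\text{a $p$-group acting faithfully on at most $w$ points has order at most
$\Delta_w$.}
\end{equation}

Fix an extension $|\cdot|_p$ to $\C$ of the $p$-adic absolute value, with
$|p|_p=1/p$. Recall that a root of unity $\zeta\ne1$ satisfies $|\zeta-1|_p<1$ if
and only if its order is a power of $p$, and that always
$|\zeta-1|_p\ge p^{-1/(p-1)}$. Given a finite group $H\subset GL(w,\C)$, we put
\[
\|v\|=\max_{h\in H}\max_{i\le w}|(hv)_i|_p\qquad(v\in\C^w).
\]
The associated operator norm on matrices is ultrametric and submultiplicative,
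and $\|h\|=1$ for $h\in H$. All norms in this section are of this kind.

Let $O_p(G)$ denote the largest normal $p$-subgroup of a finite group $G$. The
first lemma is standard and goes back in substance to Minkowski.

\begin{lem}\label{exp}
Let $G\subset GL(d,\C)$ be finite and let $J$ be an integer with $p^J\ge d$. If
the order of $g\in G$ is a power of $p$, then $g^{p^J}\in O_p(G)$.
\end{lem}

\begin{proof}
We compute in the ring $\{a\mid\|a\|\le1\}$ modulo its ideal $\{a\mid\|a\|<1\}$,
which contains $p$. The elements of $G$ congruent to $1$ form a normal subgroup.
It is a $p$-group, since their eigenvalues satisfy $|\zeta-1|_p<1$. If
$\zeta_1,\dots,\zeta_d$ are the eigenvalues of $g$, then
$(g-1)^d\equiv\prod_i(g-\zeta_i)=0$. Hence
$g^{p^J}-1\equiv(g-1)^{p^J}\equiv0$.
\end{proof}

The next lemma is the key step.

\begin{lem}\label{key}
Let $H\subset GL(W)$ be finite, with $\dim W=w$. Let $N$ be an Abelian
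$p$-subgroup that is not normal in $H$, and let $Z$ be the group of scalars in
$N$. Assume that no element of $N\setminus Z$ centralizes a conjugate $N'\ne N$
of $N$. Then $[N:Z]\le\Delta_w^{15}$.
\end{lem}

\begin{proof}
Write $n=[N:Z]$ and $\Delta=\Delta_w$, and let $M$ be the normalizer of $N$ in
$H$. Note that $n>1$, as $N$ is not normal.

\emph{Orbits.} Let $N$ act on $H/M$. If $x\notin M$, the stabilizer of $xM$
normalizes $N'=xNx^{-1}\ne N$, so it permutes the at most $w$ weight spaces of
$N'$ in $W$. The kernel of this action centralizes $N'$, and so equals $Z$. By
\eqref{leg}, every orbit $\Omega\ne\{M\}$ has at least $n/\Delta$ elements. Its
cardinality is a power of $p$, and therefore
\begin{equation}\label{orb}
|\#\Omega|_p\le\Delta/n .
\end{equation}

\emph{Projections.} Let $\lambda$ be a weight of $N$ on $W$. For each other
weight $\mu$ choose $b_\mu\in N$ with $\lambda(b_\mu)\ne\mu(b_\mu)$. The
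projection onto the weight space of $\lambda$ is
\[
P_\lambda=\prod_{\mu\ne\lambda}
\frac{b_\mu-\mu(b_\mu)}{\lambda(b_\mu)-\mu(b_\mu)} .
\]
There are at most $w-1$ factors, so $\|P_\lambda\|\le\Delta$. Now let $H$ act on
$\End(W)$ by conjugation. This action is isometric. The projection of $\End(W)$
onto the weight space of a character $\gamma$ of $N$ is
\[
Q_\gamma:a\mapsto\sum_{\lambda/\mu=\gamma}P_\lambda aP_\mu .
\]
By the ultrametric inequality, any sum of $Q_\gamma$'s has norm at most
$\Delta^2$.

\emph{The congruence.} The space of $N$-fixed points in $\End(W)$ contains $N$
but no other conjugate of $N$, so it is not $H$-invariant. Hence some irreducible
$H$-submodule $U$ of $\End(W)$ has both the trivial weight and a nontrivial
weight of $N$. Let $\Gamma_1,\dots,\Gamma_r$ be the orbits of $M$ on the weights
of $U$. These weights are trivial on $Z$, so
\begin{equation}\label{r}
2\le r\le\min(n,w^2).
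\end{equation}
The operator $E_i=\sum_{\gamma\in\Gamma_i}Q_\gamma$ on $U$ commutes with $M$. By
Schur's lemma, $\sum_{x\in H/M}xE_ix^{-1}$ is a scalar $s_i$. Since
$\sum_iE_i=1$, we have $\sum_is_i=[H:M]$.

Take a nonzero $v\in U$ of weight $\gamma\in\Gamma_i$. Then
\[
s_iv=\sum_{x\in H/M}Q_\gamma\,xE_ix^{-1}v .
\]
The coset $M$ contributes $v$. Every term has norm at most $\Delta^4\|v\|$.
Moreover the terms are constant along $N$-orbits, because
$Q_\gamma b=\gamma(b)Q_\gamma$ and $b^{-1}v=\gamma(b)^{-1}v$ for $b\in N$. Thus
\eqref{orb} gives $|s_i-1|_p\le\Delta^5/n$. It also gives
$|[H:M]-1|_p\le\Delta/n$. Since $r-1=([H:M]-1)-\sum_i(s_i-1)$, we conclude that
\[
|r-1|_p\le\Delta^5/n .
\]

In other words $n\le\Delta^5q$, where $q$ is the largest power of $p$ dividing
$r-1$. By \eqref{r} we have $q<n$. Both are powers of $p$, so $\Delta^5\ge p$.
This means that $t=5(w-1)/(p-1)$ is at least $1$, and Bernoulli's inequality
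gives $\Delta^5=p^t\ge1+t(p-1)\ge w$. Using \eqref{r} again, we find
$n\le\Delta^5w^2\le\Delta^{15}$.
\end{proof}

\section{On Jordan's theorem for finite groups}\label{s2}

In this section $G\subset GL(d,\C)$ is finite and $d>1$. We say that two
subgroups commute if they do so elementwise.

\begin{lem}\label{sub}
Let $B$ be an Abelian $p$-subgroup of $G$ not contained in $O_p(G)$. There is a
$B$-invariant subspace $W\subset\C^d$, of dimension $w\ge p/30$, such that
\begin{itemize}
\item[(i)] every weight space of $B$ in $W$ has dimension at most $w/2$;
\item[(ii)] the elements of $B$ that are scalar on $W$ form a subgroup of index
at most $p^{30w/p}$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to find $W\ne0$ satisfying (i) and (ii). Indeed, (i) forces the index
in (ii) to be at least $p$, whence $w\ge p/30$. We may also replace $B$ by a
conjugate.

The conjugates of $B$ do not all commute, for they would then generate a normal
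$p$-subgroup. Among the non-Abelian groups generated by two conjugates $B_1,B_2$
of $B$, choose a minimal one, $H$. It has an irreducible submodule $W\subset\C^d$
of dimension $w\ge2$. Replace $H,B_1,B_2$ by their images in $GL(W)$. By
minimality,
\begin{equation}\label{min}
\text{any two $H$-conjugates of $B_1$ either commute or generate $H$.}
\end{equation}

\emph{Case 1: some $xB_1x^{-1}$, with $x\in H$, does not commute with $B_1$.}
These two groups generate $H$, so they have no common eigenvector. Hence each
weight space $V$ of $B_1$ satisfies $V\cap xV=0$. This proves (i) for $B_1$.

Commutation is an equivalence relation on the $H$-conjugates of $B_1$. Indeed, if
two of them commute with a third, they lie in its centralizer, which is a proper
subgroup, and \eqref{min} applies. The equivalence class of $B_1$ generates an
Abelian $p$-group $N$. It is not normal, since it does not contain $xB_1x^{-1}$.
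If $N'=yNy^{-1}\ne N$, then $yB_1y^{-1}$ is not in the class of $B_1$, so $N$ and
$N'$ generate $H$. An element of $N$ centralizing $N'$ is thus central in $H$,
hence scalar. Lemma \ref{key} now gives (ii) for $B_1\subset N$.

\emph{Case 2: the $H$-conjugates of $B_1$ all commute.}
They generate an Abelian normal subgroup $N$, and $H=NB_2$. By irreducibility,
$B_2$ permutes the weight spaces of $N$ transitively. As $B_2$ is Abelian, an
element that preserves one of them preserves them all. It then centralizes
$NB_2$, and so belongs to the group $Z$ of scalars in $B_2$. Therefore the
translates of an eigenvector of $N$ by representatives of $B_2/Z$ are linearly
independent. Their span is $H$-invariant, so they form a basis of $W$. Thus the
$B_2$-module $W$ is induced from a character of $Z$, and its weight spaces are
lines. Also $[B_2:Z]\le\Delta_w$ by \eqref{leg}. So (i) and (ii) hold for $B_2$.
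\end{proof}

We now iterate this lemma. The cost is controlled by the familiar observation
that when sets are merged, all but the largest at least double in size.

\begin{pro}\label{syl}
Let $P$ be a Sylow $p$-subgroup of $G$, and let
$J=J_p=\lceil\log d/\log p\rceil$. Then $O_p(G)$ has an Abelian subgroup $A_p$
with
\[
\log_p[P:A_p]\le(423+60\log_2J)\,d/p .
\]
\end{pro}

\begin{proof}
Put $O=O_p(G)$. Representations of $p$-groups are monomial, so $P$ permutes the
lines spanned by the vectors of some basis $e_1,\dots,e_d$. By \eqref{leg}, the
subgroup $A$ of diagonal elements of $P$ has index at most $p^{2d/p}$. We take
$A_p=A\cap O$, and we have to bound $[A:A_p]=[AO:O]$.

Start with $B=A$. As long as $B\not\subset O$, replace $B$ by a proper subgroup
$B'$, chosen as follows.
\begin{itemize}
\item[(a)] If some nontrivial weight of $B$ on $\C^d$ has a weight space of
dimension at least $pJ$, let $B'$ be the kernel of that weight.
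\item[(b)] Otherwise, take $W$ from Lemma \ref{sub}, and let $B'$ consist of the
elements of $B$ that are scalar on $W$.
\end{itemize}
Call $\log_p[BO:B'O]$ the cost of the step. The costs add up to $\log_p[AO:O]$.

In a step (a), the group $BO/B'O$ is cyclic, so the cost is at most $J$ by Lemma
\ref{exp}. The space of fixed vectors gains at least $pJ$ dimensions. Hence these
steps cost at most $d/p$ in all.

A step (b) costs at most $30w/p$, where $w=\dim W$. Let $V_1,\dots,V_s$ be the
weight spaces of $B$ in $\C^d$ that meet $W$ nontrivially, $V_1$ being one of
largest dimension. Each is spanned by some of the $e_i$, and they all lie in a
single weight space of $B'$. Put a mark on each $e_i$ lying in one of
$V_2,\dots,V_s$. By (i), this makes at least $w/2$ marks.

Suppose that $e_i$ receives a mark, and that its weight space has dimension $m$
before the step and $m'$ after it. Then
\[
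m<pJ,\qquad m'\ge2m,\qquad m'\ge w\ge p/30 .
\]
The first inequality holds because, in case (b), at most one weight space has
dimension $\ge pJ$. Weight spaces only grow during the process. So if $e_i$ is
marked $t\ge2$ times, then $2^{t-2}p/30<pJ$. Thus each $e_i$ receives at most
$7+\log_2J$ marks, and $\sum w\le2d(7+\log_2J)$, the sum being over all steps
(b). These steps therefore cost at most $(420+60\log_2J)\,d/p$ in all. Adding
$d/p$ for the steps (a) and $2d/p$ for $[P:A]$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jordan}]
The groups $O_p(G)$ are normal and have coprime orders, so they commute with one
another. Hence $\prod_pA_p$ is an Abelian subgroup of $G$. Its index is
$k=\prod_pp^{a_p}$, where $a_p$ is an integer with
$0\le a_p\le(423+60\log_2J_p)\,d/p$. If $p>423d$, then $J_p=1$ and so $a_p=0$.
Next, $\log_2J_p$ is at most the number of integers $i\ge0$ with $2^i<J_p$, that
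is, with $p<d^{2^{-i}}$. By Mertens' estimate,
$\sum_{p\le x}(\log p)/p\le c\log x$ for all $x\ge1$, with $c$ absolute.
Therefore
\[
\frac{\log k}{d}\le423\sum_{p\le423d}\frac{\log p}{p}
+60\sum_{i\ge0}\ \sum_{p<d^{2^{-i}}}\frac{\log p}{p}
\le423c\log(423d)+120c\log d .\qedhere
\]
\end{proof}

\begin{rem}
A finite group with an Abelian subgroup of index $k$ has a characteristic Abelian
subgroup of index at most $k^2$ (Chermak--Delgado, see \cite[Theorem 1.41]{Is}).
So the subgroup in Theorem \ref{jordan} can be taken normal, after doubling $C$.
We will not need this.
\end{rem}

\section{From finite groups to amenable groups}\label{s3}

The version of the next statement with normal subgroups is
\cite[Proposition 1.1]{BP}. As there, we approximate by finite subgroups. We
write these down explicitly, using the cocycle averaging that underlies
\cite[Lemme 5.11]{BS}.

\begin{pro}\label{amen}
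Suppose that every finite subgroup of $U(d)$ has an Abelian (resp.\ normal
Abelian) subgroup of index at most $k$. If $G\subset U(d)$ is amenable as a
discrete group, then its closure $K$, and hence $G$ itself, has such a subgroup
too.
\end{pro}

\begin{proof}
The Tits alternative \cite[Theorem 1]{Ti} states that a subgroup of $GL(d,\C)$
with no non-Abelian free subgroup has a solvable subgroup of finite index. This
applies to $G$. The identity component $T$ of $K$ is then a solvable compact
connected Lie group, that is, a torus. Let $m=[K:T]<\infty$, choose a section
$s:K/T\to K$, and define $f:K\to T$ by
\[
f(g)=\prod_{x\in K/T}g\,s(x)\,s(gx)^{-1}.
\]
Each factor lies in the Abelian group $T$. It follows that
$f(gh)=f(g)\cdot gf(h)g^{-1}$, and that $f(tg)=t^mf(g)$ for $t\in T$. By the
first identity, $F_n=\{g\in K\mid f(g)^{n!}=1\}$ is closed under products. By the
second, and since $T$ is divisible, $F_n$ meets each coset of $T$ in a translate
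of $\{t\in T\mid t^{m\cdot n!}=1\}$. So the $F_n$ form an increasing sequence of
finite subgroups whose union is dense in $K$.

Each $F_n$ has a finite nonempty set of Abelian (resp.\ normal Abelian) subgroups
of index at most $k$, and intersection with $F_{n-1}$ maps this set into the
preceding one. By K\"onig's lemma we can choose such subgroups $L_n\subset F_n$
with $L_{n-1}=L_n\cap F_{n-1}$ for all $n$. Then $\bigcup L_n$ has index at most
$k$ in $\bigcup F_n$, and its closure is the required subgroup of $K$.
\end{proof}

\section{Consequence for random unitaries and characters}\label{s4}

It remains to prove a variant of \cite[Lemmas 5.5 and 5.6]{BP}. A union bound and
the pigeonhole principle suffice.

\begin{lem}\label{ana}
Let $K\subset U(d)$ be a compact group with an Abelian subgroup of index $k$, and
let $\chi$ be the trace on $K$. Then
\[
\int_{U(d)}\sup_{g\in K}|\tr(ug)|\,m_{U(d)}(du)\le\sqrt{2\log(4^dk)}
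\qquad\text{and}\qquad
\|\chi\|_{\psi_2}\ge\frac{d}{2\sqrt{1+\log(6^dk)}} .
\]
\end{lem}

\begin{proof}
After a unitary conjugation, the Abelian subgroup is diagonal. Let
$t_1,\dots,t_k$ represent its left cosets. Let $S$ be the set of the matrices
$t_j\delta$, where $\delta$ is diagonal with entries in $\{\pm1,\pm i\}$. For
every $u\in U(d)$,
\[
\sup_{g\in K}|\tr(ug)|\le\max_j\sum_{l=1}^d|(ut_j)_{ll}|
\le\sqrt2\,\max_{s\in S}\Re\tr(us).
\]
Let $u$ be Haar distributed, so that each $\tr(us)$ has the law of $\tr u$. This
law is rotation invariant. The moment $\E|\tr u|^{2n}$ is the dimension of the
commutant of $U(d)$ on $(\C^d)^{\otimes n}$, which is at most $n!$ by Schur--Weyl
duality. Hence, for $\theta>0$,
\[
\E\,e^{\theta\Re\tr u}
=\sum_{n\ge0}\frac{(\theta/2)^{2n}}{(n!)^2}\,\E|\tr u|^{2n}\le e^{\theta^2/4}.
\]
Jensen's inequality gives
$\E\max_{s\in S}\Re\tr(us)\le\theta^{-1}\log(4^dk)+\theta/4$. The choice
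$\theta=2\sqrt{\log(4^dk)}$ proves the first bound.

For the second, cut the unit circle into six arcs of length $\pi/3$. Sort the
elements $g\in K$ according to their coset representative $t_j$ and to the arcs
containing the diagonal entries of $t_j^{-1}g$. There are at most $6^dk$ classes,
so one of them, $X$, has measure at least $(6^dk)^{-1}$. Fix $g\in X$. The
elements of $g^{-1}X$ are diagonal, with diagonal entries of real part at least
$1/2$, so $|\chi|\ge d/2$ on $g^{-1}X$. Thus $\int\exp(|\chi/c|^2)\,dm_K\le e$
implies $\exp(d^2/(4c^2))\le e\,6^dk$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\pi(G)$ is a quotient of $G$, so it is amenable as a discrete group.
By Theorem \ref{jordan} and Proposition \ref{amen}, its closure has an Abelian
subgroup of index $k$ with $\log k\le Cd\log d$. Both estimates now follow from
Lemma \ref{ana}.
\end{proof}

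\end{document}
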